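\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\e{\varepsilon}
\def\W{\Omega}
\def\loc{{\mathrm{loc}}}

\title{Smooth and singular minimizers of vectorial nonlocal energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer the vectorial nonlocal version of Hilbert's nineteenth problem. Minimizers of a smooth, uniformly convex energy of order $2s$ are smooth if $s$ is small in terms of the dimension and the ellipticity ratio, whatever the structure of the integrand. On the other hand, for every $s\in(0,1)$ there is such an energy with a singular minimizer. The estimate behind the first result also gives interior $C^{1,\alpha}$ regularity for the fractional $p$-Laplace system, for every $p>2$ if $s$ is small and for every $s<\frac12$ if $p$ is large.
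\end{abstract}

\maketitle

\section{Introduction}

This paper is about systems $Lu=0$, where $u:\R^N\to\R^m$,
\begin{align}\label{L}
Lu(x):=\mathrm{p.v.}\int_{\R^N}a\left(\frac{u(x)-u(y)}{|x-y|^s}\right)\frac{dy}{|x-y|^{N+s}},
\end{align}
$s\in(0,1)$, and $a:\R^m\to\R^m$ is odd and strictly monotone. If $m=1$, the regularity theory rests on comparison and truncation arguments. If $m\geq2$, neither is available for a general field $a$.

We replace them by the mechanism that drives the theory of zero order kernels of Chang-Lara and Salda\~na \cite{CS}, which goes back to Kassmann and Mimica \cite{KM}. For a weakly singular kernel, the interactions at any one scale are negligible compared with the sum of the interactions at all larger scales. It turns out that monotonicity is enough to take advantage of this.

We begin with the two problems that motivate our work and state the general estimate afterwards.

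\subsection{Hilbert's nineteenth problem and the fractional $p$-Laplace system}

Consider the energy
\begin{align}\label{energy}
\mathcal E(u):=\iint_{\R^N\times\R^N}F\left(\frac{u(x)-u(y)}{|x-y|^s}\right)\frac{dx\,dy}{|x-y|^N}.
\end{align}
We call $F\in C^\infty(\R^m)$ \emph{admissible with ratio $\Lambda\geq1$} if it is even and
\[
I\leq D^2F\leq\Lambda I,\qquad |D^kF(\xi)|\leq C_k(1+|\xi|)^{2-k}\quad\text{for all }k\geq 3 .
\]
By convexity, the local minimizers of $\mathcal E$ in an open set $\W$ are the weak solutions of $Lu=0$ in $\W$ with $a=DF$ (see Definition \ref{def:weak}). Hilbert's question takes the following form.
\begin{center}
\emph{If $F$ is admissible, is every local minimizer of $\mathcal E$ smooth?}
\end{center}

For the local energy $\int F(Du)$ the answer is classical. It is positive if $m=1$ (De Giorgi, Nash) or $N\leq 2$ (Morrey). Ne\v cas \cite{N} found a singular minimizer in large dimension, and the dimensions were later lowered in \cite{HLN,SY,MS}.

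In the nonlocal scalar case, gradient estimates are proved in \cite{CCV,DKLN}. For systems, the closest work is the partial regularity theory of De Filippis, Mingione, and Nowak \cite{DMN1,DMN2}. For $s>\frac12$ they obtain $C^{1,\alpha}$ regularity outside a closed set of Hausdorff dimension less than $N-2$, which is empty if $N=2$. To our knowledge, it was not known whether a minimizer of \eqref{energy} can have a singular point at all. Our first two results answer the question.

\begin{theorem}\label{thm:smooth}
There is $c=c(N)>0$ such that the following holds for every $m\geq1$. If $F$ is admissible with ratio $\Lambda$ and
\[
s\,\Lambda\,(2+\ln\Lambda)\leq c,
\]
then every local minimizer of $\mathcal E$ in $\W$ belongs to $C^\infty(\W)$.
\end{theorem}

\begin{theorem}\label{thm:singular}
For every $s\in(0,1)$ there is $N_0=N_0(s)$ with the following property. Let $N\geq N_0$ and identify $\R^m$ with the space of traceless symmetric $N\times N$ matrices. Then there is an admissible $F$ such that
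\begin{align}\label{necas}
u(x):=|x|^s\left(\frac{x\otimes x}{|x|^2}-\frac IN\right)
\end{align}
is a local minimizer of $\mathcal E$ in $\R^N$. This map is not of class $C^\beta$ near the origin for any $\beta>s$.
\end{theorem}

In Theorem \ref{thm:smooth} the ratio $\Lambda$ is arbitrary, so the system need not be close to a linear one. Theorem \ref{thm:singular} shows that no value of $s$ works for all $N$ and $\Lambda$ at once.

Our second model is the \emph{fractional $p$-Laplace system}
\begin{align}\label{plap}
\mathrm{p.v.}\int_{\R^N}\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{N+sp}}\,dy=0\qquad\text{in }\W,
\end{align}
which corresponds to $a(\xi)=J(\xi):=|\xi|^{p-2}\xi$. Uhlenbeck \cite{U} proved that solutions of the local system have H\"older continuous gradients, and the question of a fractional analogue is raised, for instance, in \cite{BDLMS}. For $m=1$, Lipschitz estimates can be found in \cite{BT}, and $C^{1,\alpha}$ estimates in \cite{GJS} (for $2\leq p<\frac2{1-s}$) and in \cite{Z} (for $p<2$ and $sp>p-1$). For $m\geq2$, see \cite{BDNS} for local boundedness and \cite{KNS} for H\"older continuity when $sp=N$. We know of no Lipschitz or $C^1$ result for $m\geq2$ and $p\neq2$. The obstacle is that the increments of $u$ solve a system with a matrix-valued kernel, for which Uhlenbeck's subsolution argument has no known counterpart.

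\begin{theorem}\label{thm:plap}
There is $c=c(N)>0$ such that the following holds for every $m\geq1$. Let $p>2$ and assume that
\[
s\leq c\,\frac{p-2}{p}\qquad\text{or}\qquad s<\frac12-\frac Np .
\]
Then every weak solution of \eqref{plap} belongs to $C^{1,\alpha}_\loc(\W)$ with $\alpha=\min\{1,p-2\}$.
\end{theorem}

This gives Uhlenbeck's theorem in the stated range only. The other values of $s$ and $p$ remain open for systems.

\subsection{General framework}

Let $p\geq2$ and write
\[
q:=p-2,\qquad \sigma:=sp .
\]
We assume that $a\in C^1(\R^m;\R^m)$ is odd and that, for all $\xi,\zeta\in\R^m$,
\begin{align}\label{ell}
Da(\xi)\zeta\cdot\zeta\geq|\xi|^q|\zeta|^2,\qquad |Da(\xi)\zeta|\leq\Lambda|\xi|^q|\zeta|,
\end{align}
where $|\xi|^0:=1$. The field $a$ need not be radial, nor a gradient. An admissible $F$ gives \eqref{ell} with $p=2$, and $J$ satisfies \eqref{ell} with $\Lambda=p-1$. With $d\nu:=(1+|y|)^{-N-\sigma}dy$, let
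\[
T(u):=\left(\int_{\R^N}|u|^{p-1}d\nu\right)^{\frac1{p-1}},\qquad
\mu(u):=\inf_{t\in\R^m}\int_{\R^N}|u-t|^q\,d\nu .
\]
If $p=2$, then $\mu(u)$ is a positive constant. If $p>2$ and $T(u)<\infty$, the infimum is attained, so $\mu(u)>0$ unless $u$ is constant a.e.

\begin{theorem}\label{thm:general}
Let $2\leq p\leq p_0$ and $\gamma\in(0,1)$. There is $C_*=C_*(N,p_0)\geq2$ such that the following holds. Assume \eqref{ell} and one of the conditions
\begin{itemize}
\item[\textbf{(H1)}] $\sigma\leq\gamma\,(C_*\Lambda)^{-1-\frac{\gamma(p-1)}{1-\gamma}}$;
\item[\textbf{(H2)}] $a=J$, $\gamma=\frac12$, and $N+\sigma\leq\frac p2$.
\end{itemize}
Then every weak solution of $Lu=0$ in $\W$ has a representative in $C^\gamma_\loc(\W)$, for which the integral \eqref{L} converges absolutely and vanishes at every point of $\W$. If $\overline{B_2}\subset\W$ and $u$ is not constant, then
\[
[u]_{C^\gamma(B_{1/2})}\leq C\left(T(u)+\frac{T(u)^{p-1}}{\mu(u)}\right)
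\]
for some $C=C(N,p,p_0,s,\Lambda,\gamma)$.
\end{theorem}

For $p=2$ this estimate is linear in $T(u)$. For $p>2$ it depends on $\mu(u)$, and so do the bounds in Theorem \ref{thm:plap}.

Section \ref{sec:idea} explains the main idea and Section \ref{sec:prelim} collects some preliminaries. Section \ref{sec:apriori} contains the lower and higher order estimates. In Section \ref{sec:weak} we transfer them to weak solutions and prove Theorems \ref{thm:smooth}, \ref{thm:plap}, and \ref{thm:general}. The singular minimizer is constructed in Section \ref{sec:singular}.

\section{On the mass of a kernel of small order}\label{sec:idea}

This section is informal and is not used in the proofs.

The kernel $|z|^{-N}$ gives the same mass to all dyadic annuli. For this reason the oscillation lemma in \cite{CS} goes from $B_\rho$ to $B_{\rho^2}$ in one step, and draws its gain from the whole region in between, whose mass is of order $|\ln\rho|$. The kernel $|z|^{-N-\sigma}$ gives mass of order $\rho^{-\sigma}$ to $B_{2\rho}\setminus B_\rho$, and mass of order $\rho^{-\sigma}/\sigma$ to $\R^N\setminus B_\rho$. Thus $1/\sigma$ takes over the role of $|\ln\rho|$.

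In \cite{CS} the gain is exploited by means of a barrier. To do without one, take $p=2$ and suppose that the $C^\gamma$ seminorm of a solution is attained at a pair $x,y$. Put $h=|x-y|$ and $E=|u(x)-u(y)|$. We subtract the equations at $x$ and $y$, with the same integration point $z$ in both, and multiply by $u(x)-u(y)$. At distance $r$ from $x$, monotonicity produces $E^2$ times the kernel. Moving the kernel from $y$ to $x$ costs at most $C\Lambda E^2(h/r)^{1-\gamma}$ times the kernel. Hence, for a large $R$ independent of $\sigma$, the region $r\geq Rh$ contributes at least
\[
\frac c\sigma\,E^2(Rh)^{-\sigma}.
\]
In the region $r<Rh$ one would normally use the maximum principle. Here we take absolute values instead and lose $C\Lambda\gamma^{-1}R^\gamma E^2(Rh)^{-\sigma}$. For small $\sigma$ the gain exceeds the loss, so no such pair exists.

Looking at an extremal pair is the idea of Ishii and Lions \cite{IL}; see \cite{BCI,BT} for scalar nonlocal equations. Using the same point $z$ in both integrals is known in probability as the basic coupling, see \cite{LW}. To obtain higher regularity we then follow the plan of \cite{CS}: we use first and second differences, with a cut-off that lets the increments of the distant part fall on the kernel.

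\section{Preliminaries}\label{sec:prelim}

We write $\omega_N:=|\partial B_1|$, $\delta_hu(x):=u(x+h)-u(x)$, and $\delta_h^2:=\delta_h\delta_h$.

\subsection{Weak solutions}

For $\e\in[0,1)$ and $r>0$ let $r_\e:=\max\{r,\e\}$, and define
\[
K_\e(z):=|z|_\e^{-N-\sigma},\qquad A_\e(t,z):=a\left(\frac t{|z|_\e^s}\right)|z|_\e^{-N-s}.
\]

\begin{definition}\label{def:weak}
A map $u\in W^{s,p}_\loc(\W;\R^m)$ with $T(u)<\infty$ is a weak solution of $Lu=0$ in $\W$ if
\begin{align}\label{weak}
\iint_{\R^N\times\R^N}A_0(u(x)-u(y),x-y)\cdot(\varphi(x)-\varphi(y))\,dx\,dy=0
\end{align}
for every $\varphi\in W^{s,p}(\R^N;\R^m)$ with compact support in $\W$. For $p=2$ and $a=DF$, it is a local minimizer if $\mathcal E(u+\varphi)-\mathcal E(u)\geq0$ for all such $\varphi$, the difference being taken under the integral sign.
\end{definition}

If $u$ is a weak solution in $\W$, then $r^{-s}u(x_0+r\,\cdot)$ is a weak solution of the same system in $(\W-x_0)/r$. To prove a local statement we may therefore work near the origin and assume that $\overline{B_2}\subset\W$.

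\subsection{Ellipticity}

\begin{lemma}
Let $2\leq p\leq p_0$ and $c_0:=4^{1-p_0}$. If \eqref{ell} holds, then
\begin{align}
|A_\e(t,z)|&\leq\Lambda|t|^{p-1}K_\e(z),\label{A1}\\
(A_\e(t,z)-A_\e(t',z))\cdot(t-t')&\geq c_0(|t|+|t'|)^q|t-t'|^2K_\e(z),\label{A2}\\
|D_zA_\e(t,z)|&\leq(N+2)\Lambda|t|^{p-1}K_\e(z)|z|_\e^{-1}\qquad(|z|\neq\e).\label{A3}
\end{align}
Moreover, for $\rho>0$ and $\beta>\sigma$,
\begin{align}\label{mass}
\int_{\R^N\setminus B_\rho}K_\e\,dz\geq\frac{\omega_N}{\sigma}\rho_\e^{-\sigma},\qquad
\int_{B_\rho}|z|^\beta K_\e\,dz\leq\frac{\omega_N}{\beta-\sigma}\rho^\beta\rho_\e^{-\sigma}.
\end{align}
\end{lemma}

\begin{proof}
Since $a(0)=0$, we have $|a(\xi)|\leq\Lambda|\xi|^{p-1}$. This gives \eqref{A1} and, with the chain rule, \eqref{A3}. For \eqref{A2}, integrate $Da$ along a segment and note that, if $|t|\geq|t'|$, then $|\theta t+(1-\theta)t'|\geq\frac14(|t|+|t'|)$ for $\theta\in[\frac34,1]$. The first bound in \eqref{mass} follows by integrating over $|z|\geq\rho_\e$. For the second, use $K_\e(z)\leq|z|^{-N}|z|_\e^{-\sigma}$ and $|z|_\e\geq\rho_\e|z|/\rho$ in $B_\rho$.
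\end{proof}

\subsection{H\"older spaces}

We use three standard facts.
\begin{itemize}
\item[\textbf{(F1)}] Let $B$ be a ball, let $\beta>0$ not be an integer, and let $b$ be smooth with $b(0)=0$ and $Db(0)=0$. If $\|\xi\|_{L^\infty(B)}\leq k$, then $\|b(\xi)\|_{C^\beta(B)}\leq C\|\xi\|_{L^\infty(B)}\|\xi\|_{C^\beta(B)}$ with $C=C(b,k,\beta,B)$. This follows from the product and composition estimates in \cite[Appendix A]{H}, applied to $b(\xi)=b_1(\xi)\xi$ with $b_1(0)=0$.
\item[\textbf{(F2)}] If $u\in C(\W)$, $\int|u|(1+|y|)^{-N-2s}dy<\infty$, and $(-\Delta)^su\in C^\beta_\loc(\W)$, where neither $\beta>0$ nor $\beta+2s$ is an integer, then $u\in C^{\beta+2s}_\loc(\W)$. See \cite{FR}.
\item[\textbf{(F3)}] If $u$ is continuous, $\beta\in(0,1]$, and $|\delta_h^2u|\leq C|h|^{1+\beta}$ in an open set for all small $h$, then $u$ is locally of class $C^{1,\beta}$ there.
\end{itemize}
We also need a variant of the iteration lemma of \cite{GG}, whose proof is in the appendix.

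\begin{lemma}\label{lem:absorb}
Let $\kappa,k,C_0,\rho_0>0$ and let $\Phi:[\frac14,\frac12]\to[0,\infty)$ be bounded. Assume that
\[
\Phi(r)\leq C_0\rho^\kappa\Phi(r+\rho)+D\rho^{-k}\qquad\text{whenever }0<\rho\leq\rho_0\text{ and }\tfrac14\leq r\leq\tfrac12-\rho .
\]
Then $\Phi(\frac14)\leq CD$ with $C=C(\kappa,k,C_0,\rho_0)$.
\end{lemma}

\section{A priori estimates}\label{sec:apriori}

\subsection{Lower order estimates}

For $x,y\in B_1$ let $d(x,y):=\min\{1-|x|,1-|y|\}$, and set $M:=N+p_0+1$. We prove the following estimate for the regularized system.

\begin{theorem}\label{thm:apriori}
Assume \eqref{ell} and either \textbf{(H1)}, with $C_*(N,p_0)$ large enough, or \textbf{(H2)}. Let $\e\in(0,1)$ and let $u$ be Lipschitz in $B_1$, with $T(u)<\infty$, $\mu(u)>0$, and
\begin{align}\label{regeq}
\int_{\R^N}A_\e(u(x)-u(z),x-z)\,dz=0\qquad\text{for all }x\in B_1 .
\end{align}
Then
\[
S:=\sup_{\substack{x,y\in B_1\\x\neq y}}d(x,y)^M\frac{|u(x)-u(y)|}{|x-y|^\gamma}\leq C\left(T(u)+\frac{T(u)^{p-1}}{\mu(u)}\right),
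\]
where $C=C(N,p,p_0,s,\Lambda,\gamma)$ does not depend on $\e$.
\end{theorem}

In this subsection $C$ may depend on all these parameters, while the numbered constants $C_1,C_2,\ldots\geq1$ depend only on $N$ and $p_0$. We write $T=T(u)$ and $\mu=\mu(u)$.

Assume that $S>0$. Since $u$ is Lipschitz and $\gamma<1$, the weighted quotient tends to zero as $|x-y|\to0$ or $d(x,y)\to0$. Hence the supremum is attained at a pair $x\neq y$, which we fix. Let
\[
d:=d(x,y),\qquad h:=|x-y|,\qquad E:=|u(x)-u(y)|=Sd^{-M}h^\gamma .
\]
For $z\in\R^N$ write
\[
r_1:=\frac{|x-z|}h,\qquad r_2:=\frac{|y-z|}h,\qquad k_1:=K_\e(x-z),\qquad k_2:=K_\e(y-z).
\]
If $|z-x|\leq\theta d$ with $\theta\leq\frac12$, then $d(x,z)$ and $d(y,z)$ are at least $(1-\theta)d$. By maximality,
\begin{align}\label{max}
|u(x)-u(z)|\leq(1-\theta)^{-M}Er_1^\gamma,\qquad |u(y)-u(z)|\leq(1-\theta)^{-M}Er_2^\gamma .
\end{align}
The same holds if $|z-y|\leq\theta d$. Finally, \eqref{regeq} implies that the function
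\[
I(z):=(u(x)-u(y))\cdot\big[A_\e(u(x)-u(z),x-z)-A_\e(u(y)-u(z),y-z)\big]
\]
has integral zero over $\R^N$.

We first reduce to the case where $h$ is much smaller than $d$.

\begin{lemma}\label{lem:reduce}
For every $\tau\in(0,1)$, either $S\leq C_\tau T$ with $C_\tau=C(N,p_0,\gamma,\tau)$, or
\begin{align}\label{alt}
h<\tau d\qquad\text{and}\qquad |u(x)|+|u(y)|\leq C_1E(d/h)^\gamma .
\end{align}
\end{lemma}

\begin{proof}
By H\"older's inequality, the average of $|u|$ over a ball of radius $r$ contained in $B_1$ is at most $C_2r^{-N}T$. Averaging \eqref{max} over $B_{\theta d}(x)$ and $B_{\theta d}(y)$, we get
\begin{align}\label{sup}
E\leq|u(x)|+|u(y)|\leq2^{M+1}E(\theta d/h)^\gamma+2C_2(\theta d)^{-N}T\qquad\text{for }0<\theta\leq\tfrac12 .
\end{align}
If $h\geq\tau d$, choose $\theta$ such that $2^{M+1}(\theta/\tau)^\gamma=\frac12$. Then $E\leq C_\tau d^{-N}T$, and $S=Ed^Mh^{-\gamma}\leq C_\tau T$. If $h<\tau d$, we may assume that $T\leq S$. Then $d^{-N}T\leq Ed^{M-N}h^{-\gamma}\leq E(d/h)^\gamma$, and \eqref{sup} with $\theta=\frac12$ gives \eqref{alt}.
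\end{proof}

The next lemma provides the gain from the large scales.

\begin{lemma}\label{lem:gain}
There is $C_3\geq2$ such that the following holds with $R:=(C_3\Lambda)^{\frac1{1-\gamma}}$ and $\rho:=Rh$. Assume \eqref{alt} with $\tau\leq\frac1{2R}$, and let
\[
W(z):=|u(x)-u(z)|+|u(y)-u(z)|,\qquad \mathcal M:=\int_{\R^N\setminus B_\rho(x)}W^qk_1\,dz .
\]
Then
\begin{align}\label{gain}
\int_{\R^N\setminus B_\rho(x)}I\,dz\geq\frac{c_0}2E^2\mathcal M-CEhd^{-M}T^{p-1}.
\end{align}
Moreover,
\begin{align}\label{Mlower}
\mathcal M\geq\frac{\omega_N}\sigma E^q\rho_\e^{-\sigma}\qquad\text{and}\qquad\mu\leq C\mathcal M .
\end{align}
\end{lemma}

\begin{proof}
Let $r_1\geq R\geq2$. Every point $\zeta$ of the segment from $x-z$ to $y-z$ satisfies $|\zeta|_\e\geq\frac12|x-z|_\e$. We add and subtract $A_\e(u(y)-u(z),x-z)$ in the definition of $I$. By \eqref{A2} and \eqref{A3},
\begin{align}\label{Ifar}
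I\geq k_1E\left(c_0W^qE-C_4\Lambda W^{q+1}r_1^{-1}\right).
\end{align}
Using \eqref{max} and $r_2\leq2r_1$ if $|z-x|\leq d/2$, and \eqref{alt} otherwise, we have
\[
W\leq X+Y,\qquad X:=C_5Er_1^\gamma,\qquad Y:=2|u(z)|\,\mathbf 1_{\{|z-x|>d/2\}} .
\]
Since $W\leq2X$ or $W\leq2Y$, it follows that $W^{q+1}\leq2XW^q+(2Y)^{p-1}$. Choose $C_3:=4C_4C_5/c_0$, so that $2C_4\Lambda Xr_1^{-1}\leq c_0E/2$. Then \eqref{Ifar} becomes
\[
I\geq\frac{c_0}2E^2W^qk_1-CEh\,\frac{|u(z)|^{p-1}}{|x-z|^{N+\sigma+1}}\,\mathbf 1_{\{|z-x|>d/2\}} .
\]
If $|z-x|>d/2$, then $1+|z|\leq5|x-z|/d$. Since $N+\sigma+1\leq M$, integration gives \eqref{gain}.

The first bound in \eqref{Mlower} follows from $W\geq E$ and \eqref{mass}. For the second, note that $\mu\leq\int W^qd\nu$. Since $|x-z|_\e\leq1+|z|$, the set $\R^N\setminus B_\rho(x)$ contributes at most $\mathcal M$ to this integral. As $\rho\leq d/2$, \eqref{max} gives $W\leq CE$ in $B_\rho(x)$. This ball therefore contributes at most $CE^q$, which is at most $C\mathcal M$ by the first bound and $\rho_\e\leq1$.
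\end{proof}

It remains to control the loss from the small scales. This is the only place in the proof of Theorem~\ref{thm:apriori} where \textbf{(H1)} or \textbf{(H2)} is used. Under \textbf{(H2)} we exploit the special role of the exponent $\frac12$ for maps into a Hilbert space, which is familiar from Minty's extension theorem \cite{Mi}.

\begin{lemma}\label{lem:loss}
There is $\tau\in(0,\frac1{2R}]$, depending only on $N$, $p$, $p_0$, $s$, $\Lambda$, and $\gamma$, such that $h<\tau d$ implies
\[
\int_{B_\rho(x)}I\,dz\geq-\frac{c_0\omega_N}{4\sigma}E^p\rho_\e^{-\sigma}.
\]
\end{lemma}

\begin{proof}
In $B_\rho(x)$ we may use \eqref{max} with $\theta=R\tau$. Since $B_\rho(x)\subset B_{2\rho}(y)$, \eqref{mass} gives, for $\beta>\sigma$,
\begin{align}\label{near}
\int_{B_\rho(x)}(r_1^\beta k_1+r_2^\beta k_2)\,dz\leq\frac{2\omega_N(2R)^\beta}{\beta-\sigma}\rho_\e^{-\sigma}.
\end{align}

\textbf{Case (H1).} Take $\tau:=\frac1{2R}$ and $\beta:=\gamma(p-1)$. Then $\beta-\sigma\geq\gamma/2$, because $\sigma\leq\gamma/2$. By \eqref{A1} and \eqref{max},
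\[
|I|\leq2^{M(p-1)}\Lambda E^p(r_1^\beta k_1+r_2^\beta k_2).
\]
By \eqref{near},
\[
\int_{B_\rho(x)}|I|\,dz\leq C_6\,\gamma^{-1}\Lambda\,(C_3\Lambda)^{\frac{\gamma(p-1)}{1-\gamma}}E^p\rho_\e^{-\sigma}.
\]
The claim follows from \textbf{(H1)} with $C_*:=\max\{C_3,4C_6/(c_0\omega_N)\}$.

\textbf{Case (H2).} Define $\eta$ by $1-\eta=(1-R\tau)^{2M}$, with $\tau$ so small that $\eta\leq\frac12$. Let
\[
X:=\frac{|u(x)-u(z)|^2}{E^2}\leq\frac{r_1}{1-\eta},\qquad Y:=\frac{|u(y)-u(z)|^2}{E^2}\leq\frac{r_2}{1-\eta},
\]
where the inequalities are \eqref{max}. Here $A_\e(t,z)=J(t)K_\e(z)$, so polarization gives
\[
2E^{-p}I=X^{q/2}(1+X-Y)k_1+Y^{q/2}(1+Y-X)k_2 .
\]
This is nonnegative if $|X-Y|\leq1$. Suppose that $Y-X>1$, and write it as $I_+-I_-$ with
\[
I_-:=X^{q/2}(Y-X-1)k_1,\qquad I_+:=Y^{q/2}(Y-X+1)k_2 .
\]
We have
\[
\frac XY\leq1-\frac1Y,\qquad\frac{Y-X-1}{Y-X+1}\leq\frac{Y-1}{Y+1}\leq1-\frac1Y,\qquad\frac{k_1}{k_2}\leq\max\left\{1,\frac{r_2}{r_1}\right\}^{N+\sigma}.
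\]
Moreover, $r_2\leq1+r_1$ implies that $1-1/Y\leq\min\{1,(r_1+\eta)/r_2\}$. Since $p/2\geq N+\sigma$,
\[
\frac{I_-}{I_+}\leq\left(1-\frac1Y\right)^{p/2}\frac{k_1}{k_2}\leq\left(1+\frac\eta{r_1}\right)^{N+\sigma}.
\]
Consequently,
\[
I_--I_+\leq\min\{1,(N+\sigma)\eta/r_1\}\,I_-\leq C(\eta/r_1)^{1/4}I_- .
\]
By the triangle inequality, $Y-X-1\leq2\sqrt X$, so $I_-\leq Cr_1^{(p-1)/2}k_1$. The case $X-Y>1$ is symmetric. Thus, in all cases,
\[
I\geq-C\eta^{1/4}E^p(r_1^\beta k_1+r_2^\beta k_2),\qquad\beta:=\frac{p-1}2-\frac14\geq\sigma+\frac14 .
\]
Since $\eta\to0$ as $\tau\to0$, the claim follows from \eqref{near}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:apriori}]
Take $\tau$ from Lemma \ref{lem:loss}. By Lemma \ref{lem:reduce} we may assume \eqref{alt}. Lemma \ref{lem:loss} and \eqref{Mlower} show that $\int_{B_\rho(x)}I\geq-\frac{c_0}4E^2\mathcal M$. Adding \eqref{gain},
\[
0=\int_{\R^N}I\,dz\geq\frac{c_0}4E^2\mathcal M-CEhd^{-M}T^{p-1}.
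\]
Since $\mu\leq C\mathcal M$ and $h\leq1$, we conclude that $S=Ed^Mh^{-\gamma}\leq CT^{p-1}/\mu$.
\end{proof}

\subsection{Higher order estimates}

We now show that a sufficiently large H\"older exponent improves by itself. In this subsection the constants may depend on $u$.

\begin{theorem}\label{thm:higher}
Let $\gamma\in(0,1)$ and let $u\in C^\gamma_\loc(\W)$ satisfy $T(u)<\infty$ and $Lu=0$ at every point of $\W$.
\begin{enumerate}
\item If $p=2$, $a=DF$ with $F$ admissible, and $\gamma>3s$, then $u\in C^\infty(\W)$.
\item If $p>2$, $a=J$, and $\gamma q>\sigma$, then $u\in C^{1,\alpha}_\loc(\W)$ with $\alpha=\min\{1,q\}$.
\end{enumerate}
\end{theorem}

In part (2), the kernel of the linearized system is bounded by a multiple of $|z|^{\gamma q-\sigma-N}$. The threshold $\gamma q=\sigma$ is exactly the zero order kernel.

\begin{proof}[Proof of (1)]
Let $Q:=Da(0)$, which is invertible, and $b(\xi):=a(\xi)-Q\xi$. Assume that $\overline{B_2}\subset\W$, and fix $\chi\in C_c^\infty(B_1)$ with $0\leq\chi\leq1$ and $\chi=1$ in $B_{1/2}$. With $\xi_z(x):=(u(x)-u(x-z))/|z|^s$, the system in $B_1$ reads
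\[
c_{N,s}\,Q(-\Delta)^su(x)=-\int_{B_1}b(\xi_z(x))\frac{\chi(z)}{|z|^{N+s}}\,dz-G(x,u(x)),
\]
where $c_{N,s}>0$ and
\[
G(x,t):=\int_{\R^N}b\left(\frac{t-u(y)}{|x-y|^s}\right)\frac{1-\chi(x-y)}{|x-y|^{N+s}}\,dy .
\]
By the bounds on $D^kF$, each derivative of the last integrand in $(x,t)$ is bounded, locally uniformly, by $C(1+|y|)^{-N-s}+C|u(y)|(1+|y|)^{-N-2s}$. Hence $G$ is smooth.

Suppose that $u\in C^\beta_\loc(\W)$ for some non-integer $\beta>0$. Then $\|\xi_z\|_{L^\infty(B_1)}\leq C|z|^{\gamma-s}$ and $\|\xi_z\|_{C^\beta(B_1)}\leq C|z|^{-s}$. By \textbf{(F1)}, $\|b(\xi_z)\|_{C^\beta(B_1)}\leq C|z|^{\gamma-2s}$, which is integrable against $|z|^{-N-s}$ in $B_1$ because $\gamma>3s$. Therefore $(-\Delta)^su\in C^\beta(B_1)$. By \textbf{(F2)} and scaling, $u\in C^{\beta'}_\loc(\W)$ for every $\beta'<\beta+2s$. The claim follows by iteration, starting from $\beta=\gamma$.
\end{proof}

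\begin{proof}[Proof of (2)]
We may assume that $u$ is not constant and that $\overline{B_2}\subset\W$. Let $\kappa:=\gamma q-\sigma>0$ and $k:=N+\sigma+2$. We use the inequality
\begin{align}\label{DJ}
|DJ(\xi)-DJ(\xi')|\leq C(|\xi|+|\xi'|)^{q-\alpha}|\xi-\xi'|^\alpha .
\end{align}
Take $\chi$ as above, $\rho\in(0,\frac14]$, and $w_z(x):=u(x)-u(x-z)$. Then $H(x)+G(x,u(x))=0$ in $B_1$, where
\begin{align*}
H(x)&:=\int_{B_\rho}J(w_z(x))\chi(z/\rho)K_0(z)\,dz,\\
G(x,t)&:=\int_{\R^N}J(t-u(y))\left(1-\chi\left(\tfrac{x-y}\rho\right)\right)K_0(x-y)\,dy .
\end{align*}
By \eqref{DJ}, the $C^{1,\alpha}$ norm of $G$ on $B_1\times\{|t|\leq\|u\|_{L^\infty(B_2)}\}$ is at most $C\rho^{-k}$. On the same set,
\begin{align}\label{coercive}
D_tG(x,t)\zeta\cdot\zeta\geq|\zeta|^2\int_{\R^N\setminus B_\rho(x)}|t-u|^qd\nu\geq(\mu(u)-C\rho^N)|\zeta|^2\geq\frac{\mu(u)}2|\zeta|^2,
\end{align}
provided that $\rho\leq\rho_0$ for some $\rho_0>0$. Below, $|h|\leq\frac18$, $\frac14\leq r\leq\frac12-\rho$, $x\in B_r$, and $\Phi_j(r):=\sup_{B_r}|\delta_h^ju|$ for $j=1,2$. The constants do not depend on $h$, $r$, or $\rho$.

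\textbf{First differences.} Since $|w_z|\leq C|z|^\gamma$, we have $|\delta_hH(x)|\leq C\rho^\kappa\Phi_1(r+\rho)$. By \eqref{coercive} and the equation,
\[
\frac{\mu(u)}2|\delta_hu(x)|\leq|G(x,u(x+h))-G(x,u(x))|\leq C\rho^\kappa\Phi_1(r+\rho)+C\rho^{-k}|h| .
\]
Lemma \ref{lem:absorb} gives $\Phi_1(\frac14)\leq C|h|$. By scaling, $u$ is locally Lipschitz in $\W$.

\textbf{Second differences.} Suppose that $u\in C^{1,\beta}_\loc(\W)$ with $0\leq\beta<\alpha$, where $\beta=0$ stands for Lipschitz continuity. Let $\beta':=\min\{\alpha,\beta+\kappa\}$. We have $|w_z|\leq C|z|$ and $|\delta_hw_z|\leq C\min\{|h||z|^\beta,|z||h|^\beta\}$. By \eqref{DJ},
\[
|\delta_h^2J(w_z)-DJ(w_z)\delta_h^2w_z|\leq C|z|^{q-\alpha}\min\{|h||z|^\beta,|z||h|^\beta\}^{1+\alpha}.
\]
Let $\lambda:=q-\sigma+\beta(1+\alpha)$, and note that $\lambda>\beta'$. The integral of the right-hand side against $K_0$ over $B_1$ is at most
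\[
C|h|^{1+\lambda}+C|h|^{1+\alpha}\int_{|h|}^1t^{\lambda-\alpha-1}dt\leq C|h|^{1+\beta'} .
\]
Hence $|\delta_h^2H(x)|\leq C\rho^\kappa\Phi_2(r+\rho)+C|h|^{1+\beta'}$. Since $u$ is Lipschitz, we also have
\[
\left|\delta_h^2[G(\cdot,u)](x)-D_tG(x,u(x))\,\delta_h^2u(x)\right|\leq C\rho^{-k}|h|^{1+\alpha}.
\]
Together with \eqref{coercive}, these bounds give $\Phi_2(r)\leq C\rho^\kappa\Phi_2(r+\rho)+C\rho^{-k}|h|^{1+\beta'}$. By Lemma \ref{lem:absorb}, \textbf{(F3)}, and scaling, $u\in C^{1,\beta'}_\loc(\W)$. We reach $\beta'=\alpha$ after finitely many steps.
\end{proof}

\section{Regularity of weak solutions}\label{sec:weak}

A weak solution is not known in advance to be bounded, so we approximate it by solutions of \eqref{regeq}.

\begin{lemma}\label{lem:approx}
Assume \eqref{ell} and let $u$ be a nonconstant weak solution in $\W\supset\overline{B_2}$. For small $\e>0$ there is a solution $u_\e$ of \eqref{regeq} that is Lipschitz in $B_1$ and equals $u$ outside $B_1$. As $\e\to0$,
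\[
u_\e\to u\text{ in }L^p(B_1),\qquad T(u_\e)\to T(u),\qquad\liminf\mu(u_\e)\geq2^{-q}\mu(u).
\]
\end{lemma}

\begin{proof}
\textbf{Existence.} We extend maps $w\in L^p(B_1)$ by zero and define, for $x\in B_1$,
\[
\mathcal T_\e w(x):=\int_{\R^N}A_\e\big((u+w)(x)-(u+w)(y),x-y\big)\,dy .
\]
Since $K_\e(x-y)\leq C_\e(1+|y|)^{-N-\sigma}$, \eqref{A1} shows that $\mathcal T_\e:L^p(B_1)\to L^{p'}(B_1)$ is bounded and hemicontinuous. By the oddness of $a$ and \eqref{A2},
\begin{align}\label{mono}
2\langle\mathcal T_\e w-\mathcal T_\e w',w-w'\rangle\geq c_0[w-w']_\e^p,\qquad [w]_\e^p:=\iint|w(x)-w(y)|^pK_\e(x-y)\,dx\,dy .
\end{align}
Keeping only $|y|>2$, we see that $[w]_\e\geq c\|w\|_{L^p(B_1)}$ with $c>0$ independent of $\e$. So $\mathcal T_\e$ is monotone and coercive, and the Browder--Minty theorem gives $w_\e$ with $\mathcal T_\e w_\e=0$. Let $u_\e:=u+w_\e$.

\textbf{Convergence.} By \eqref{mono},
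\begin{align}\label{conv}
c_0[w_\e]_\e^p\leq-2\langle\mathcal T_\e0,w_\e\rangle=-\iint_{B_2\times B_2}f_\e\cdot g_\e\,dx\,dy-2\int_{B_1}\tilde f\cdot w_\e\,dx,
\end{align}
where
\begin{gather*}
f_\e:=A_\e(u(x)-u(y),x-y)K_\e(x-y)^{-1/p},\qquad g_\e:=(w_\e(x)-w_\e(y))K_\e(x-y)^{1/p},\\
\tilde f(x):=\int_{\R^N\setminus B_2}A_0(u(x)-u(y),x-y)\,dy .
\end{gather*}
Here $\tilde f\in L^{p'}(B_1)$, and $f_\e\to f_0$ in $L^{p'}(B_2\times B_2)$ by \eqref{A1} and dominated convergence. Hence $[w_\e]_\e$ is bounded. Along a subsequence, $w_\e\rightharpoonup w$ in $L^p(B_1)$ and $g_\e\rightharpoonup g$ in $L^p(\R^{2N})$. Testing away from the diagonal, we find that $g=(w(x)-w(y))K_0(x-y)^{1/p}$. Thus $w$ is a valid test function in \eqref{weak}, and the right-hand side of \eqref{conv} tends to zero. It follows that $w_\e\to0$ in $L^p(B_1)$, and hence that $T(u_\e)\to T(u)$. The claim on $\mu$ is trivial for $q=0$. For $q>0$ it follows from $|u-t|^q\leq2^q(|u_\e-t|^q+|w_\e|^q)$.

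\textbf{Lipschitz continuity.} Fix $\e$ with $\mu(u_\e)>0$ and let $G(x,t):=\int A_\e(t-u_\e(y),x-y)\,dy$ for $x\in B_1$. This map is continuous and $G(\cdot,0)$ is bounded. By \eqref{A3}, it is Lipschitz in $x$, uniformly for bounded $t$. By \eqref{A2},
\begin{align}\label{Gmono}
(G(x,t)-G(x,t'))\cdot(t-t')\geq c_0\max\left\{\nu(\R^N)|t-t'|^p,\ \mu(u_\e)|t-t'|^2\right\}.
\end{align}
Since $G(x,u_\e(x))=0$ a.e., taking $t'=0$ shows that $u_\e\in L^\infty(B_1)$. Using \eqref{Gmono} again, for a.e.\ $x,x'\in B_1$,
\[
c_0\,\mu(u_\e)|u_\e(x)-u_\e(x')|\leq|G(x,u_\e(x'))-G(x',u_\e(x'))|\leq C_\e|x-x'| .
\]
By continuity, the Lipschitz representative satisfies \eqref{regeq} everywhere in $B_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $u$ be nonconstant and $\overline{B_2}\subset\W$. Apply Theorem \ref{thm:apriori} to $u_\e$ and let $\e\to0$ along a sequence for which $u_\e\to u$ a.e. This gives the estimate and, by scaling, $u\in C^\gamma_\loc(\W)$. Both \textbf{(H1)} and \textbf{(H2)} imply that $\gamma(p-1)>\sigma$. By \eqref{A1} and dominated convergence, the integral $Lu$ is then absolutely convergent and continuous in $\W$. For $\varphi\in C_c^\infty(\W)$, \eqref{weak} now reads $2\int Lu\cdot\varphi=0$, so $Lu=0$ in $\W$.
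\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Take $p=p_0=2$ and $\gamma:=(2+\ln\Lambda)^{-1}$. Then $(C_*\Lambda)^{\gamma/(1-\gamma)}\leq eC_*$, so \textbf{(H1)} holds with $c:=(2eC_*^2)^{-1}$. This choice also gives $\gamma>3s$. The claim follows from Theorems \ref{thm:general} and~\ref{thm:higher}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plap}]
Take $\gamma=\frac12$ and $c\leq\frac14$. Either hypothesis implies that $\sigma<q/2$. By Theorems \ref{thm:general} and \ref{thm:higher}, it suffices to check \textbf{(H1)} or \textbf{(H2)}. The condition $s<\frac12-\frac Np$ implies \textbf{(H2)}. Suppose instead that $\sigma\leq cq$. If $p>4N$, then $s<\frac14<\frac12-\frac Np$, and \textbf{(H2)} holds again. If $p\leq p_0:=4N$, then $\Lambda=p-1\leq4N$ and $\sigma\leq4Nc$, so \textbf{(H1)} holds for $c=c(N)$ small enough.
\end{proof}

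\section{A singular minimizer}\label{sec:singular}

In this section we prove Theorem \ref{thm:singular}. The map \eqref{necas} is the $s$-homogeneous version of the map of Ne\v cas \cite{N}, in the traceless form of \cite{HLN}. The integrand has to be found by a different method, since $F$ sees only one increment of $u$ at a time. We add to the quadratic energy a convex term that acts only on the pairs of points where a component of $u$ almost attains its $C^s$ seminorm.

Fix $s\in(0,1)$, let $N\geq2$, and write
\[
D^sv(x,y):=\frac{v(x)-v(y)}{|x-y|^s},\qquad \Psi(e):=e\otimes e-\frac IN\quad(e\in\partial B_1).
\]
We give $\R^m$ the Frobenius product, so that $\xi\cdot\Psi(e)=\xi e\cdot e$. The component of $u$ that we study is
\[
v(x):=u(x)e_1\cdot e_1=v_0(x)-\frac{|x|^s}N,\qquad v_0(x):=x_1^2|x|^{s-2}.
\]

\begin{lemma}\label{lem:pairs}
There are $N_0$ and $\theta>0$, depending only on $s$, such that for $N\geq N_0$ the open set $U:=\{(x,y):x\neq y,\ D^sv(x,y)>\theta\}$ is not empty, and every $(x,y)\in U$ satisfies $x,y\neq0$ and
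\begin{align}\label{reverse}
|x|^{-N}v(x)<|y|^{-N}v(y).
\end{align}
\end{lemma}

\begin{proof}
We first study $v_0$ in $\R^2$. Let $H:=\sup D^sv_0$. For $x=(1,t)$ and $y=(2t^2/s,t)$, with $t>0$ small,
\[
v_0(x)\geq1-t^2,\qquad v_0(y)\leq4s^{-2}t^{2+s},\qquad|x-y|^s\leq1-2t^2 .
\]
Hence $H>1$. By homogeneity we may restrict to pairs with $|x-y|=1$. On these pairs $D^sv_0$ is continuous, and it tends to zero at infinity because $|\nabla v_0(x)|\leq C|x|^{s-1}$. So $H$ is finite and attained, and the positive superlevel sets are compact.

Let $(x,y)$ be a maximizer with $|x-y|=1$. Then $y\neq0$, since $v_0(x)\leq|x|^s$ and $H>1$. Differentiating in $y$, we get $\nabla v_0(y)=sH(x-y)\neq0$. As $v_0\geq0$, this forces $v_0(y)>0$. By Euler's identity, $H(x-y)\cdot y=v_0(y)>0$, and therefore $|x|>|y|$. By compactness and homogeneity, there is $\eta=\eta(s)\in(0,\frac13)$ such that, for all $x\neq y$ in $\R^2$,
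\begin{align}\label{plane}
D^sv_0(x,y)\geq H-3\eta\quad\implies\quad v_0(y)\geq2\eta|x|^s\ \text{ and }\ |x|\geq(1+\eta)|y|>0 .
\end{align}
The map $x\mapsto(x_1,|(x_2,\ldots,x_N)|)$ is $1$-Lipschitz and preserves both $|x|$ and $v_0$. Hence \eqref{plane} holds in $\R^N$ with the same $H$ and $\eta$.

Let $\theta:=H-2\eta$, and choose $N_0>1/\eta$ with $\eta(1+\eta)^{N_0}>1$. For $N\geq N_0$ we have $|D^sv-D^sv_0|\leq1/N<\eta$. Thus $U$ is not empty and \eqref{plane} applies in $U$. There $v(y)\geq\eta|x|^s$, so
\[
|y|^{-N}v(y)\geq\eta(1+\eta)^N|x|^{s-N}>|x|^{s-N}\geq|x|^{-N}v(x).\qedhere
\]
\end{proof}

From now on $N\geq N_0$. Let $g\in C^\infty(\R)$ be even and convex, with $g=0$ in $[-\theta,\theta]$ and $g'>0$ in $(\theta,\infty)$. Define
\[
F_0(\xi):=\frac12|\xi|^2,\qquad F_1(\xi):=\int_{\partial B_1}g(\xi e\cdot e)\,de .
\]
Both functions are smooth, even, convex, and invariant under $\xi\mapsto O\xi O^T$ for orthogonal $O$. Let $L_j$ be the operator \eqref{L} with $a=DF_j$. Since $D^su$ is bounded and $u$ is smooth away from the origin, $L_ju(x)$ is defined for $x\neq0$. For $j=1$ the integral converges absolutely, because $DF_1$ vanishes near zero.

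The map $L_ju$ is homogeneous of degree $-s$, and $L_ju(Ox)=O\,L_ju(x)\,O^T$. A traceless symmetric matrix that commutes with every orthogonal map fixing $e$ is a multiple of $\Psi(e)$. Hence there are real numbers $\lambda_0,\lambda_1$ such that
\begin{align}\label{eigen}
L_ju(x)=\lambda_j|x|^{-s}\Psi(x/|x|)\qquad\text{for }x\neq0 .
\end{align}
We check in Lemma \ref{lem:sign} of the appendix that $\lambda_0>0$. The main point is that $\lambda_1$ has the opposite sign.

\begin{lemma}\label{lem:negative}
It holds that $\lambda_1<0$.
\end{lemma}

\begin{proof}
Multiply \eqref{eigen} by $|x|^{-N}u(x)$ and integrate over $B_2\setminus B_1$. We have $DF_1(\xi)=\int g'(\xi e\cdot e)\Psi(e)\,de$, and by rotation invariance every direction $e$ gives the same contribution. With $w(x):=|x|^{-N}v(x)$, we obtain
\[
\lambda_1|\Psi(e_1)|^2\ln2=\iint_{\{1\leq|x|<2\}}g'(D^sv(x,y))\,w(x)\,\frac{dx\,dy}{|x-y|^{N+s}} .
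\]
This integral converges absolutely, and its integrand is homogeneous of degree $-2N$ in $\R^{2N}$. Up to null sets, both $\{1\leq|x|<2\}$ and $V:=\{1\leq|x-y|<2\}$ are fundamental domains for the dilation $(x,y)\mapsto(2x,2y)$. We may therefore integrate over $V$ instead. The integrand vanishes unless $(x,y)\in U$ or $(y,x)\in U$. Since $V$ is symmetric and $g'$ is odd,
\[
\lambda_1|\Psi(e_1)|^2\ln2=\iint_{U\cap V}g'(D^sv(x,y))\,\big(w(x)-w(y)\big)\,\frac{dx\,dy}{|x-y|^{N+s}} .
\]
The set $U$ is a nonempty open cone, so $U\cap V$ has positive measure. On this set the integrand is negative, by \eqref{reverse}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:singular}]
Let $t:=-\lambda_0/\lambda_1>0$, so that $L_0u+tL_1u=0$ in $\R^N\setminus\{0\}$. It remains to modify $F_0+tF_1$ at infinity and to extend the equation across the origin.

Fix $k>\sup|D^su|$. Let $\zeta\in C_c^\infty(\R^m)$ be radial and equal to one for $|\xi|\leq2k$. Let $\psi\in C^\infty(\R)$ be convex, with $\psi=0$ in $(-\infty,k^2]$ and $\psi'=1$ in $[4k^2,\infty)$. Set
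\[
F(\xi):=F_0(\xi)+t\,\zeta(\xi)F_1(\xi)+C\psi(|\xi|^2).
\]
The Hessian of $\psi(|\xi|^2)$ is nonnegative, and it is at least $2I$ for $|\xi|\geq2k$. Hence $D^2F\geq I$ if $C$ is large. Since $F$ is smooth, even, and equal to a quadratic polynomial outside a compact set, it is admissible. It agrees with $F_0+tF_1$ for $|\xi|\leq k$. Thus, for $a=DF$, we have $Lu=0$ in $\R^N\setminus\{0\}$, and \eqref{weak} holds for $\varphi\in C_c^\infty(\R^N\setminus\{0\})$.

Finally, $u\in H^1_\loc(\R^N)$ and $T(u)<\infty$. So the left-hand side of \eqref{weak} is continuous in the $H^s$ norm on maps $\varphi$ supported in any fixed ball. Since $2s<N$, a point has zero $H^s$ capacity, and \eqref{weak} extends to every compactly supported $\varphi\in H^s(\R^N)$. Therefore $u$ is a weak solution in $\R^N$ and, by convexity, a local minimizer.
\end{proof}

\section{Open problems}

Our results leave the following questions unanswered.
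\begin{enumerate}
\item What is the least dimension in which \eqref{energy} can have a singular minimizer? Does it stay bounded as $s\to0$?
\item The minimizer \eqref{necas} is continuous. Can a minimizer of \eqref{energy} be discontinuous, or unbounded?
\item Are weak solutions of the system \eqref{plap} of class $C^1$ for all $s\in(0,1)$ and $p>1$? The energy obtained formally as $s\to1$ has density $\int_{\partial B_1}|Du\,e|^p\,de$, which for $N,m\geq2$ and $p\neq2$ is not a function of $|Du|$. So Uhlenbeck's theorem does not decide even this limit.
\end{enumerate}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:absorb}]
Choose $\bar\rho\leq\min\{\rho_0,\frac18\}$ with $C_0\bar\rho^\kappa\leq2^{-k-1}$. Let $r_0:=\frac14$ and $r_{j+1}:=r_j+2^{-j}\bar\rho$, so that $r_j<\frac12$ for all $j$. Then
\[
\Phi(r_j)\leq2^{-k-1}\Phi(r_{j+1})+2^{jk}\bar\rho^{-k}D .
\]
Since $\Phi$ is bounded, iteration gives $\Phi(\frac14)\leq2\bar\rho^{-k}D$.
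\end{proof}

\begin{lemma}\label{lem:sign}
The constant $\lambda_0$ in \eqref{eigen} is positive.
\end{lemma}

\begin{proof}
Let $P(x):=x_1x_2$ and consider the entry
\[
u_{12}(x)=P(x)|x|^{s-2}=\frac1{\Gamma(1-s/2)}\int_0^\infty P(x)e^{-\tau|x|^2}\tau^{-s/2}\,d\tau .
\]
The distribution $(-\Delta)^su_{12}$ is homogeneous of degree $-s>-N$, so it is determined by its restriction to $\R^N\setminus\{0\}$. By \eqref{eigen}, it is a positive multiple of $\lambda_0P(x)|x|^{-s-2}$. Thus $\lambda_0$ has the sign of $\int u_{12}(-\Delta)^s\varphi\,dx$, where $\varphi:=Pe^{-|x|^2}$. This integral converges absolutely, since $|(-\Delta)^s\varphi|\leq C(1+|x|)^{-N-2s}$.

The Fourier transform of $Pe^{-\tau|x|^2}$ is $-P$ times a positive Gaussian. By Plancherel's theorem, $\int Pe^{-\tau|x|^2}(-\Delta)^s\varphi\,dx>0$ for every $\tau>0$. The claim follows from Fubini's theorem.
\end{proof}

\end{document}
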